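\documentclass[11pt,a4paper,reqno]{article}
\usepackage[a4paper,width=160mm,top=25mm,bottom=30mm]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{question}[theorem]{Question}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\newcommand{\KK}{\mathsf K}
\newcommand{\TT}{\mathcal T}
\newcommand{\AAA}{\mathbb A}
\newcommand{\where}[1]{\hfill{\footnotesize$\downarrow$ proof in Section~\ref{#1}}}

\begin{document}
\title{Coarse simple connectivity and fat minors:\\ amplification, planarity, the fat minor conjecture}
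\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study graphs whose cycle space is generated by cycles of bounded length. We prove that if such a graph excludes some finite graph as a fat minor, then it is quasi-isometric to a planar graph. The constants are uniform, and no symmetry or bound on the degrees is assumed.

Albrechtsen conjectured that the fat minor conjecture, which is false in general, holds in this class. Our results prove this for every excluded graph that is not a forest. They also show that a simply connected length space either is quasi-isometric to a planar graph or has every finite graph as an asymptotic minor. The main step is an amplification phenomenon: in this class, one sufficiently fat $K_{3,3}$ forces a fat copy of any prescribed clique.
\end{abstract}

\section{Introduction}

Many theorems of structural graph theory say that a graph either contains a given minor or has a simple description. Coarse graph theory asks which of these statements survive when the graph is seen from far away, so that disjointness is replaced by large distance and isomorphism by quasi-isometry.

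Let us fix the terminology. The graphs $G$ that we study are simple and connected. They may be infinite, and need not be locally finite. We write $d_G$ or $d$ for the graph distance, and call two sets of vertices \emph{$r$-apart} if their distance is at least $r$. Given a finite graph $X$ and an integer $q\ge1$, a \emph{$q$-fat model} of $X$ in $G$ is a family of connected sets $V_x$, $x\in V(X)$, and $E_e$, $e\in E(X)$, such that
\begin{itemize}
\item $E_e$ meets $V_x$ whenever $x$ is an end of $e$,
\item any other two sets of the family are $q$-apart.
\end{itemize}
One may always take $E_{xy}$ to be a path from $V_x$ to $V_y$. If such a model exists, $X$ is a \emph{$q$-fat minor} of $G$. If one exists for every $q$, then $X$ is an \emph{asymptotic minor} of $G$. An infinite graph is called planar if it has no $K_5$ or $K_{3,3}$ minor; for countable graphs, this is the usual notion.

The fat minor conjecture of Georgakopoulos and Papasoglu \cite{GP} predicted that a graph with no $q$-fat $X$ minor is quasi-isometric, with constants depending only on $X$ and $q$, to a graph with no $X$ minor. This holds for some small graphs $X$, such as $K_3$ \cite{Man,GP}, $K_4$ \cite{AJKW} and $K_{2,t}$ \cite{FP,ADG1}. It was disproved by Davies, Hickingbotham, Illingworth and McCarty \cite{DHIM}. It is now known to fail for $K_{2,2,2}$ \cite{ADG2}, and to fail even if the target is only required to exclude some larger minor \cite{AD}.

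We say that $G$ is \emph{$\kappa$-generated} if its cycle space over $\mathbb F_2$ is generated by cycles of length at most $\kappa$. This is a coarse and homological form of simple connectivity. It holds, for some $\kappa$, for hyperbolic graphs and for Cayley graphs of finitely presented groups. Albrechtsen proved the coarse Menger conjecture for $\kappa$-generated graphs. She observed that the counterexamples above are not of this kind, and put forward the following statement \cite[Conjecture~5.3]{Alb}.

\begin{conjecture}\label{conj}
For every finite graph $X$ and all $q,\kappa$, every $\kappa$-generated graph with no $q$-fat $X$ minor is quasi-isometric, with constants depending only on $X$, $q$ and $\kappa$, to a graph with no $X$ minor.
\end{conjecture}

The evidence recorded in \cite{Alb} concerns graphs with many symmetries. Albrechtsen and Hamann \cite{AH} treated planar $X$ when $G$ is locally finite and quasi-transitive. MacManus \cite{Mac} treated non-planar $X$ when $G$ is a locally finite Cayley graph of a finitely presented group. Our main theorem needs no symmetry, and its target is planar whatever the excluded graph is.

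\begin{theorem}\label{thm:main}
For every $t$, there is a constant $c$ such that the following holds. Let $G$ be a $\kappa$-generated graph with no $q$-fat $K_t$ minor. Then there is a planar graph $P$ with $V(G)\subset V(P)$, all of whose vertices lie within distance $162$ of $V(G)$, such that
\[
\forall u,v\in V(G),\qquad \tfrac1{162}\,d_P(u,v)\le d_G(u,v)\le c\,(q+\kappa)\,d_P(u,v).
\]
\where{sec:end}
\end{theorem}

\begin{corollary}\label{cor:conj}
Conjecture~\ref{conj} holds for every finite graph $X$ that is not a forest.\where{sec:end}
\end{corollary}

\begin{remark}
We do not treat the case where $X$ is a forest. Our arguments only reduce it to the case where $G$ is a tree, in which the hypothesis on cycles plays no role. For fat trees in general graphs, see \cite{NSS}.
\end{remark}

In general, excluding a large clique is much weaker than being planar: graphs drawn on a torus have no $K_8$ minor. The next theorem explains why the difference disappears here, and it is the heart of the paper.

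\begin{theorem}\label{thm:amp}
For every $t$, there is a constant $c$ such that every $\kappa$-generated graph with a $c(q+\kappa)$-fat $K_{3,3}$ minor has a $q$-fat $K_t$ minor.\where{sec:amp}
\end{theorem}

These results leave only three possibilities at large scale. Fat minors of length spaces are defined as for graphs; see \cite{GP}.

\begin{corollary}\label{cor:tri}
Let $G$ be a $\kappa$-generated graph or a simply connected length space. Then exactly one of the following holds:
\begin{enumerate}
\item $G$ is quasi-isometric to a tree, and all its asymptotic minors are forests;
\item $G$ is quasi-isometric to a planar graph, and its asymptotic minors are exactly the finite planar graphs;
\item every finite graph is an asymptotic minor of $G$.\where{sec:end}
\end{enumerate}
\end{corollary}

Let us describe the method. Babson and Benjamini \cite{BB} and Tim\'ar \cite{T1,T2} showed that short generating cycles make minimal cutsets coarsely connected. In particular, the level sets of a distance function are connected in a suitable sense. This fact already drives the arguments of \cite{AH,Alb}.

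To prove Theorem~\ref{thm:amp}, we apply the hypothesis to the distance from a fat $K_{3,3}$. Each level set then carries all the cycles of $K_{3,3}$. A count borrowed from Mac~Lane's planarity criterion \cite{ML} shows that it either passes three times along one edge or contains a claw. Both outcomes lead to a fat $K_{3,n}$. Connectivity of level sets turns this into three large grids sharing a side, in which any graph can be drawn.

To deduce Theorem~\ref{thm:main}, we show that when there is no fat $K_{3,3}$, the level sets carry compatible cyclic orders. We then draw the graph layer by layer, allowing crossings only between parts that are close in $G$. Layerings of this kind are a standard tool; see for instance \cite{FP,ADG1}. The remaining crossings are removed by the following theorem \cite{Dav}, a version of which was obtained independently by Chang, Conroy, Tan and Zheng \cite{CCTZ}. A \emph{string graph} is the intersection graph of a family of path-connected subsets of the plane.

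\begin{theorem}[Davies, 2025]\label{thm:davies}
For every finite string graph $S$, there is a planar graph $P$ with $V(P)=V(S)$ and $\frac{1}{23660800}\,d_S\le d_P\le162\,d_S$.
\end{theorem}

\paragraph{Structure of the paper} Section~\ref{sec:levels} collects the consequences of the connectivity of level sets. In Section~\ref{sec:amp}, we prove Theorem~\ref{thm:amp}. The cyclic orders are built in Section~\ref{sec:orders} and used in Section~\ref{sec:planar} to construct planar graphs; these two sections do not depend on Section~\ref{sec:amp}. Section~\ref{sec:end} completes the proofs, and Section~\ref{sec:question} discusses a weaker hypothesis.

\section{Level sets are connected}\label{sec:levels}

\subsection{Definitions and first reductions}

Call a graph \emph{triangle-generated} if it is $3$-generated. Let $G^\kappa$ be obtained from $G$ by joining all pairs of vertices at distance at most $\kappa$, so that $d_{G^\kappa}=\lceil d_G/\kappa\rceil$.

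\begin{lemma}\label{lem:power}
If $G$ is $\kappa$-generated, then $G^\kappa$ is triangle-generated. A $q$-fat minor of $G$ is a $\lceil q/\kappa\rceil$-fat minor of $G^\kappa$. A $(\lceil q/\kappa\rceil+2)$-fat minor of $G^\kappa$ is a $q$-fat minor of $G$.
\end{lemma}

\begin{proof}
Modulo triangles, each edge of $G^\kappa$ equals a geodesic of $G$, and each cycle of $G$ of length at most $\kappa$ vanishes. This gives the first statement, and the second is immediate. For the third, sets that are $(\lceil q/\kappa\rceil+2)$-apart in $G^\kappa$ are $(q+\kappa)$-apart in $G$. Replacing their edges by geodesics makes them connected in $G$ and only adds vertices within distance $\kappa/2$.
\end{proof}

A minor of a $q$-fat minor is a $q$-fat minor: to contract $xy$, take the union of $V_x$, $E_{xy}$ and $V_y$. We recognise complete bipartite graphs as follows.

\begin{lemma}\label{lem:bip}
Let $A_1,\dots,A_m$ be connected sets that are pairwise $3q$-apart, and likewise $B_1,\dots,B_n$. If $d(A_i,B_j)=q$ for all $i,j$, then $K_{m,n}$ is a $q$-fat minor.
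\end{lemma}

\begin{proof}
Join $A_i$ to $B_j$ by a geodesic. It lies within distance $q$ of both $A_i$ and $B_j$, so it is $q$-apart from the other geodesics and from the other sets.
\end{proof}

\subsection{Heights}

Given a non-empty connected set $B$, we call $h=d(\cdot,B)$ the \emph{height}. A path is \emph{vertical} if the height is strictly monotone along it. Choose for each $v\notin B$ a \emph{parent}, that is, a neighbour of height $h(v)-1$. Following parents gives a vertical path $\gamma_v$ from $v$ to $B$, whose vertex of height $z$ is denoted by $v^{(z)}$. If a vertical path $\gamma$ contains a vertex $v$ of height $y$, and if $A\subset\{|h-y|\le a\}$, then
\begin{equation}\label{eq:vert}
d(\gamma,A)\ge\tfrac12\big(d(v,A)-a\big).
\end{equation}
Indeed, a vertex of $\gamma$ at distance $s$ from $v$ is at distance at least $\max(d(v,A)-s,\,s-a)$ from $A$.

For $z\ge1$ and a component $Z$ of $\{h\ge z\}$, we set $\partial Z=Z\cap\{h=z\}$. The next lemma is a form of the results of \cite{BB,T1,T2}; see also \cite[Lemma~5.1]{AH}.

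\begin{lemma}\label{lem:conn}
If $G$ is triangle-generated, then $\partial Z$ is connected.
\end{lemma}

\begin{proof}
Suppose that $\partial Z$ splits into non-empty sets $S,S'$ with no edge between them. Let $F$ be the set of edges from $S$ to $\{h=z-1\}$. If a triangle contains an edge of $F$, then its third vertex has height $z-1$ or lies in $S$, and in both cases it contains exactly two edges of $F$. Hence every cycle meets $F$ evenly. But $Z$ is connected, and so is its complement, since $\gamma_v$ avoids $Z$ when $v\notin Z$. So some cycle enters $Z$ through $S$, leaves it through $S'$, and meets $F$ exactly once.
\end{proof}

\subsection{From parallel paths to grids}

The following argument is modelled on the usual proof of Halin's grid theorem \cite{Hal}. We write $\TT\square\mathsf P_n$ for the Cartesian product of a tree $\TT$ with a path on $n$ vertices.

\begin{lemma}\label{lem:ladder}
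For all $m\ge2$ and $n\ge1$, there is a constant $c$ such that the following holds whenever $G$ is triangle-generated and $L\ge cq$. Suppose that two connected sets $B,T$ are $L$-apart and are joined by paths $P_1,\dots,P_m$ that are pairwise $L$-apart. Then $\TT\square\mathsf P_n$ is a $q$-fat minor of $G$, for some tree $\TT$ on $\{1,\dots,m\}$.
\end{lemma}

\begin{proof}
Let $h=d(\cdot,B)$ and $H=\lfloor L/10\rfloor$. Let $x_i$ be the last vertex of height $H$ on $P_i$, traversed from $B$ to $T$. The paths $\gamma_i=\gamma_{x_i}$ are pairwise $(L-2H)$-apart, hence $5q$-apart. All $x_i$ lie in the component of $\{h\ge H\}$ that contains $T$.

Let $y\in[10q,H-10q]$ be a multiple of $10q$. By Lemma~\ref{lem:conn}, the vertices $x_i^{(y)}$ lie in a connected set $\Sigma_y$ of height $y$. The balls of radius $2q$ around them are disjoint. Join $i$ and $j$ if $\Sigma_y$ contains a path between the $i$th and $j$th balls whose inner vertices avoid all the balls. The resulting graph is connected, so it has a spanning tree $\TT_y$. For an edge $ij$ of $\TT_y$, extend such a path by geodesics to $x_i^{(y)}$ and $x_j^{(y)}$, and call the result a \emph{rung}. It lies in $\{|h-y|\le2q\}$. By \eqref{eq:vert}, it is $q$-apart from $\gamma_l$ for $l\ne i,j$.

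If $c$ is large, then $n(m-1)$ values of $y$ give the same tree $\TT$. Split them into $n$ consecutive groups of $m-1$ values. In each group, use one value for each edge of $\TT$ and keep the corresponding rung. Represent the vertex $(i,k)$ by the subpath of $\gamma_i$ running from $3q$ below the $k$th group to $3q$ above it. The rungs and the intermediate subpaths of the $\gamma_i$ represent the edges.
\end{proof}

If $\TT$ has at least $t\ge3$ leaves and $n\ge t^2$, then $\TT\square\mathsf P_n$ has a $K_t$ minor. Indeed, contract the copies of $\mathsf P_n$ over $t$ leaves, and use a separate copy of $\TT$ to join each pair. If $\TT$ has fewer than $t$ leaves, then it is covered by $t$ paths.

\begin{corollary}\label{cor:grid}
For every finite planar graph $X$, there is a constant $c$ such that a triangle-generated graph with a $cq$-fat $K_3$ minor has a $q$-fat $X$ minor.
\end{corollary}

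\begin{proof}
A fat $K_3$ satisfies the hypothesis of Lemma~\ref{lem:ladder} with two paths, which gives a long fat ladder. The two sides and the rungs of the ladder satisfy the hypothesis with many paths. The resulting graph $\TT\square\mathsf P_n$ has a large clique or a large grid as a minor, hence it has an $X$ minor.
\end{proof}

\begin{proposition}\label{prop:k3m}
For every $t$, there are $m$ and $c$ such that a triangle-generated graph with a $cq$-fat $K_{3,m}$ minor has a $q$-fat $K_t$ minor.
\end{proposition}

\begin{proof}
We may assume that $t\ge3$. Every finite graph has a subdivision with a three-page book embedding \cite{BK}. So some subdivision of $K_t$ has vertex set $\{1,\dots,s\}$ and edges split into three pages, none of which contains edges $ij$ and $kl$ with $i<k<j<l$. Set $m=t^3s^4$ and $n=\max(s,t^2)$.

Take an $L$-fat model of $K_{3,m}$, with sets $A_1,A_2,A_3,B_1,\dots,B_m$ and paths $P_{ai}$ from $A_a$ to $B_i$. For each $a$, run the proof of Lemma~\ref{lem:ladder} with $B=A_a$ and the paths $P_{ai}$, where $T$ is the union of the other sets and paths of the model. We obtain vertices $x_{ai}$ and a model of $\TT_a\square\mathsf P_n$ within distance $H-5q$ of $A_a$.

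Let $C_i$ be the union of $B_i$ and of the three subpaths from $x_{ai}$ to $B_i$. The sets $C_i$ are pairwise $L$-apart, and they are $H$-apart from each $A_a$. Join $C_i$ to the set representing $(i,n)$ in the $a$th model by the remaining top part of $\gamma_{x_{ai}}$. This gives a $q$-fat model of the graph made of the three products $\TT_a\square\mathsf P_n$ and of $m$ \emph{hubs}, the $i$th hub being adjacent to $(i,n)$ in each product.

If some $\TT_a$ has $t$ leaves, we are done. Otherwise, some $s^4$ indices lie on a single path in each of the three trees. By two applications of the Erd\H os--Szekeres theorem, $s$ of them appear in the same order, up to reversal, along the three paths. Passing to a minor, we get three grids with $s$ columns and $n$ rows, the $i$th column of each being attached to the $i$th of $s$ hubs.

Use one grid for each page. Route an edge $ij$ along the $|i-j|$th row, counted from the hubs. Add to the $k$th hub the part of its column that reaches the row of the longest edge at $k$ in that page. If $i<k<j$, all edges at $k$ in the page of $ij$ are shorter than $ij$, so these routes do not conflict. This gives a $K_t$ minor.
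\end{proof}

\section{Proof of Theorem~\ref{thm:amp}}\label{sec:amp}

By Lemma~\ref{lem:power} and Proposition~\ref{prop:k3m}, it suffices to prove the following.

\begin{proposition}\label{prop:amp}
For every $n$, there is a constant $c$ such that a triangle-generated graph with a $cq$-fat $K_{3,3}$ minor has a $q$-fat $K_{3,n}$ minor.
\end{proposition}

\subsection{Graphs lying over $K_{3,3}$}

Write $\KK=K_{3,3}$. Consider a multigraph with a map to a subdivision of $\KK$ that sends each edge to an edge or a vertex. It is \emph{full} if the induced map onto the cycle space of $\KK$ is surjective. That space has dimension $4$. A full graph has a finite subgraph that is minimal among full subgraphs. In such a subgraph all degrees are at least $2$, and the induced map is injective, since otherwise one could delete an edge of a non-zero element of its kernel.

\begin{lemma}\label{lem:claw}
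Let $\Delta$ be a full multigraph with a homomorphism to $\KK$, and call the image of an edge its \emph{type}. Assume that there are at most two edges of each type. Then there are three distinct types and a connected subgraph of $\Delta$ that contains no edge of these types but is incident with an edge of each.
\end{lemma}

\begin{proof}
We may assume that $\Delta$ is minimal. We may also assume that each vertex is incident with at most two types, as otherwise a single vertex is the required subgraph.

Suppose that a vertex $w$ has degree at least $3$. It is incident with two edges of one type $e$, and with an edge of another type $e'$. By injectivity, the other ends $u_1,u_2$ of the two edges of type $e$ are distinct. Each $u_i$ is incident with an edge of some type $f_i\ne e$. If $f_1\ne f_2$, then the path $u_1wu_2$ and the types $e',f_1,f_2$ are as required. If $f_1=f_2$, let $x$ be the common image of $u_1$ and $u_2$, and let $f'$ be the third edge of $\KK$ at $x$. The edges of types $e$ and $f_1$ end, over $x$, only at $u_1$ and $u_2$, which are not incident with type $f'$. Hence every cycle of $\Delta$ has an even number of edges of type $f'$. This contradicts fullness.

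It remains to exclude the case where $\Delta$ is a disjoint union of four cycles. We use Mac~Lane's count \cite{ML}. The images of these cycles, together with their sum, are five non-zero elements of the cycle space of $\KK$. Each has at least four edges, and each edge of $\KK$ belongs to at most two of them. This gives $20\le18$.
\end{proof}

\subsection{Projecting onto a fat model}

Assume that $G$ is triangle-generated and has no $q$-fat $K_{3,n}$ minor. Set
\[
h_0=10q\,(117^3n+1),\qquad \ell=20\,n\,h_0,\qquad R=29\ell,
\]
and suppose for a contradiction that $\KK$ has a $10R$-fat model, with paths $P_e$ as edges.

We first straighten the edges. Write each edge as $e=uw$, with $u$ in the first class of the bipartition. Let $x_e$ be the last vertex of $P_e$ at distance $R$ from $V_u$, and let $\sigma_e(0),\dots,\sigma_e(R)=x_e$ be a geodesic from $V_u$ to $x_e$. Put $H_u=V_u$, and let $H_w$ be the union of $V_w$ and of the three subpaths from $x_e$ to $V_w$. The six sets $H_v$ are pairwise $R$-apart. Each $\sigma_e$ is $8R$-apart from the other $\sigma_{e'}$ and from the $H_v$ with $v\notin e$. Moreover, $\sigma_e(s)$ is at distance $s$ from $H_u$ and $R-s$ from $H_w$.

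Let $h$ be the distance from the union of all $H_v$ and $\sigma_e$, and let $N=\{h\le h_0\}$. A vertex $a\in N$ lies \emph{over $e=uw$ at position $s$} if $d(a,\sigma_e)\le h_0$ and $s=d(a,H_u)\in[\ell,28\ell)$. In that case $d(a,\sigma_e(s))\le2h_0$. Any other vertex of $N$ is within distance $2\ell$ of a unique $H_v$, and we say that it lies \emph{over $v$}. Since $\ell>3h_0+1$, the neighbours in $N$ of a vertex over $e$ are again within distance $h_0$ of $\sigma_e$. We have therefore defined a map from $G[N]$ to a subdivision of $\KK$ that sends each edge to an edge or a vertex.

Split the positions of each edge into $27$ consecutive blocks of $\ell$ positions. Call them alternately \emph{strips} and \emph{gaps}, starting and ending with a strip. There are $9\cdot13=117$ gaps in all. We also regard the six vertices of $\KK$ as \emph{terminal gaps}. The \emph{column} of a non-terminal gap of $e$ is the ball of radius $2h_0$ around $\sigma_e(s)$, where $s$ is a middle position of the gap. It contains every vertex of $N$ at that position. The vertices of $N$ that are not over the gap are at distance at least $\ell/4$ from $\sigma_e(s)$.

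Fix a multiple $y$ of $10q$ with $0<y<h_0$, and let $\Lambda$ be the graph induced by $\{h=y\}$.

\begin{claim}\label{cl:full}
The graph $\Lambda$ is full.
\end{claim}

\begin{proof}
Each cycle of $\KK$ is the image of a cycle $C$ of height $0$. Write $C$ as a sum of triangles, and let $D$ be the sum of those having a vertex of height less than $y$. Then $C+D$ lies in $\{h\le y\}$. It is also the sum of the other triangles, so it lies in $\{h\ge y\}$. The triangles of $D$ lie in $N$ and have image zero. Hence $C+D$ is an element of the cycle space of $\Lambda$ with the same image as $C$.
\end{proof}

A \emph{crossing} of a strip is a component of the part of $\Lambda$ over that strip that reaches both its first and its last position.

\begin{claim}\label{cl:two}
No strip has three crossings that are pairwise $3q$-apart.
\end{claim}

\begin{proof}
Let $A_1,A_2,A_3$ be such crossings, over $e$. Choose positions $s_1,\dots,s_n$ in the strip, spaced by $10h_0$. For each $j$, take a vertex of each $A_i$ at position $s_j$, and a vertical path from it to height $0$. These paths end on $\sigma_e([s_j-y,s_j+y])$. Let $B_j$ be the union of this segment and of the parts of the three paths of height at most $y-q$. Then $B_j$ is connected, lies within distance $2h_0$ of $\sigma_e(s_j)$, and satisfies $d(A_i,B_j)=q$. Lemma~\ref{lem:bip} gives a $q$-fat $K_{3,n}$.
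\end{proof}

\subsection{Every level contains a claw}

\begin{claim}\label{cl:claw}
There are three columns, on distinct edges of $\KK$, and a connected subset of $\{|h-y|\le2q\}$ at distance exactly $q$ from each of them.
\end{claim}

\begin{proof}
For each strip, choose a maximal family of crossings that are pairwise $3q$-apart. By Claim~\ref{cl:two}, it has at most two members. Attach each other crossing to one member by a geodesic of length less than $3q$. This groups the crossings into at most two \emph{ports}. Together with its geodesics, each port is a connected subset of $\{|h-y|\le2q\}$.

Call \emph{joints} the components of the graph obtained from $\Lambda$ by deleting all crossings. A joint cannot traverse a strip, so it meets at most one gap. Let $\Gamma$ be the bipartite graph whose vertices are the ports and the joints meeting a gap, a port and a joint being adjacent if $\Lambda$ has an edge between them. It maps homomorphically to the subdivision of $\KK$ whose vertices are the strips and the gaps.

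The graph $\Gamma$ is full. Indeed, a cycle of $\Lambda$ induces an element of the cycle space of $\Gamma$. A component over a strip that is not a crossing reaches at most one end of the strip, so the cycle leaves it through that end an even number of times. Hence the two elements have the same image, and Claim~\ref{cl:full} applies.

Let $\Gamma'$ be a minimal full subgraph of $\Gamma$. Its cycle space has dimension $4$ and its degrees are at least $2$, so it has at most six vertices of degree at least $3$. A \emph{window} consists of a non-terminal gap and its two neighbouring strips. Each edge $e$ of $\KK$ has seven disjoint windows. Choose one over which all vertices of $\Gamma'$ have degree $2$, and call its gap $g_e$.

By injectivity, the components of $\Gamma'$ over this window are paths. Call such a path a \emph{pass} if $\Gamma'$ continues from its two ends on opposite sides of the window. By fullness there is at least one pass, and there are at most two, since each uses a port of the first strip. Any other component containing a vertex over $g_e$ would end in two distinct ports of the same strip. Together with a pass, this would give three ports, which is impossible. So every vertex of $\Gamma'$ over $g_e$ is an inner vertex of a pass.

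Delete the inner vertices of all passes, contract each remaining component of $\Gamma'$, and put the passes back as edges. We obtain a full multigraph with a homomorphism to $\KK$ and at most two edges of each type. Apply Lemma~\ref{lem:claw}. It gives three edges $e_1,e_2,e_3$ of $\KK$ and a connected subgraph of $\Gamma'$ that has no vertex over any $g_{e_i}$, but contains an end of a pass over each $e_i$.

The corresponding ports and joints form a connected subset of $\{|h-y|\le2q\}$. Its distance from the columns of the $g_{e_i}$ is at least $\ell/4-3q-2h_0>q$. For each $i$, the ports and joints of the pass over $e_i$ contain a path from this set into the column of $g_{e_i}$. That path stays over $e_i$, far from the other two columns. Add it to the set, up to its first vertex at distance $q$ from the column.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:amp}]
There are $117^3n$ possible values of $y$, so Claim~\ref{cl:claw} gives the same three columns for $n$ of them. The corresponding connected sets are pairwise $6q$-apart, because of their heights. The columns are connected and pairwise $3q$-apart. Lemma~\ref{lem:bip} gives a $q$-fat $K_{3,n}$, a contradiction. Since $10R$ equals $q$ times a constant depending only on $n$, the proposition follows.
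\end{proof}

\section{Level sets are cyclically ordered}\label{sec:orders}

In this section and the next, $G$ is triangle-generated and has no $q$-fat $K_{3,3}$ minor. We fix a vertex $o$, and set $h=d(o,\cdot)$ and $W=3000q$.

\begin{proposition}\label{prop:order}
For all $z\ge W$ and all components $Z$ of $\{h\ge z\}$, one can choose a cyclic order on $\partial Z$ so that the following hold.
\begin{enumerate}[label=\textup{(O\arabic*)}]
\item\label{O1} Let $a_1,a_2,a_3,a_4\in\partial Z$ appear in this cyclic order, with $\{a_1,a_3\}$ and $\{a_2,a_4\}$ being $W$-apart. If $A,B\subset Z$ are connected, with $a_1,a_3\in A$ and $a_2,a_4\in B$, then $d(A,B)<6q$.
\item\label{O2} Let $Z'\subset Z$ be a component of $\{h\ge z+W\}$. Let $a_1,a_2,a_3,a_4\in\partial Z'$ appear in this cyclic order and be pairwise $10W$-apart. Then $a_1^{(z)},\dots,a_4^{(z)}$ appear in $\partial Z$ in this cyclic order or in the reverse one.
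\end{enumerate}
\end{proposition}

\subsection{Construction of the orders}

Fix $z$ and $Z$. We read the order at the lower height $y=z-1000q$.

\begin{lemma}\label{lem:noclaw}
Let $10q\le\rho\le500q$, and let $a_1,a_2,a_3\in\partial Z$ be such that the vertices $n_i=a_i^{(y)}$ are pairwise $5\rho$-apart. Then no connected set $S\subset\{|h-y|\le\rho\}$ satisfies $d(S,\gamma_{a_i})\ge q$ and $d(S,n_i)\le\rho$ for $i=1,2,3$.
\end{lemma}

\begin{proof}
Let $A_i=\gamma_{a_i}\cap\{|h-y|\le\rho+2q\}$. These paths are pairwise $3q$-apart. Given $S$, extend it along a geodesic towards each $n_i$ until its distance from $A_i$ is $q$. This extension stays within distance $\rho$ of $n_i$, so it is far from the other two paths. Call the resulting set $B_1$. Let $B_2=\{h\le y-\rho-3q\}$. Let $B_3$ be the union of $Z$ and of the parts of the $\gamma_{a_i}$ of height at least $y+\rho+3q$. Lemma~\ref{lem:bip} gives a $q$-fat $K_{3,3}$.
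\end{proof}

Let $\mathcal N$ be a maximal subset of $\{a^{(y)}:a\in\partial Z\}$ whose points are pairwise $200q$-apart. For $n\in\mathcal N$, fix a path $\gamma^n=\gamma_a$ with $a\in\partial Z$ and $a^{(y)}=n$, and let $U_n$ be the ball of radius $10q$ around $n$. By Lemma~\ref{lem:conn}, $\mathcal N$ lies in a connected set $\Sigma$ of height $y$.

A \emph{link} between distinct $n,n'\in\mathcal N$ is a path in $\Sigma$ from $U_n$ to $U_{n'}$ whose inner vertices avoid all the balls. Let $J$ be the graph on $\mathcal N$ in which two points are adjacent if there is a link between them, and fix one link for each edge. The graph $J$ is connected. Every link is $10q$-apart from $\mathcal N$, hence $5q$-apart from every $\gamma^n$ by \eqref{eq:vert}.

\begin{lemma}\label{lem:links}
The graph $J$ has maximum degree at most $2$. A link is at distance more than $40q$ from every point of $\mathcal N$ other than its two ends in $J$. The links of distinct edges are $4q$-apart.
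\end{lemma}

\begin{proof}
Each failure contradicts Lemma~\ref{lem:noclaw} with $\rho=40q$. In the first case, take for $S$ the union of $U_n$ and of three links at $n$. In the second, take the link itself. In the third, take the two links and a geodesic between them.
\end{proof}

Thus $J$ is a cycle or a possibly infinite path, and it defines a cyclic order on $\mathcal N$. For $a\in\partial Z$, choose $\nu(a)\in\mathcal N$ within distance $200q$ of $a^{(y)}$. Order $\partial Z$ cyclically according to $\nu$, each fibre being an interval ordered arbitrarily.

We need two more pieces of notation. The \emph{anchor} of $a\in\partial Z$ is the union of $U_{\nu(a)}$ and a geodesic from $\nu(a)$ to $a^{(y)}$. It lies in $\{|h-y|\le100q\}$, within distance $1210q$ of $a$. The \emph{trace} of a finite path of $J$ is the walk that follows its links, and crosses the ball of each inner vertex $n$ along two geodesics through $n$. It lies in $\{|h-y|\le10q\}$.

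\subsection{Proof of Proposition~\ref{prop:order}}

\begin{proof}[Proof of \ref{O1}]
Suppose that $d(A,B)\ge6q$. The points $\nu(a_i)$ are distinct: $\nu(a_1),\nu(a_3)$ are far from $\nu(a_2),\nu(a_4)$, and fibres are intervals. At least three of the four arcs between them are finite paths of $J$. Let $Q_1,Q_2,Q_3$ be their traces. By Lemma~\ref{lem:links}, they are pairwise $4q$-apart.

Let $A^+$ be the union of $A$, of the parts of $\gamma_{a_1},\gamma_{a_3}$ of height at least $y$, and of the anchors of $a_1,a_3$. Define $B^+$ likewise. These connected sets are $3q$-apart. Indeed, the added parts of $A^+$ and $B^+$ are at distance at least $W-2420q$ from each other. The anchors lie far below $Z$. Finally, the vertex of $\gamma_{a_1}$ or $\gamma_{a_3}$ of height $z-s$ is at distance at least $\max(s,6q-s)$ from $B$, and symmetrically for $A$.

Each $Q_i$ joins $A^+$ to $B^+$, so it has a subwalk $Q_i'$ at distance exactly $q$ from both, with one end realising each distance. One end of $Q'_i$ is within $1211q$ of $\{a_1,a_3\}$, and the other within $1211q$ of $\{a_2,a_4\}$. Hence $Q_i'$ has a vertex at distance $1500q$ from $\{a_1,a_3\}$. Moving by at most $20q$, we find a vertex $p_i$ of $Q_i'$ that lies on a link and is $1480q$-apart from all four $a_j$.

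The links of the other two traces are $4q$-apart from $p_i$, and their inner balls are $30q$-apart from it. By \eqref{eq:vert}, $\gamma_{p_i}$ is $2q$-apart from these traces. Let $C$ be the union of $\{h\le y-110q\}$ and, for each $i$, of the part of $\gamma_{p_i}$ from its lowest vertex at distance $q$ from $Q_i'$ down to $o$. Then $C$ is connected, it is $3q$-apart from $A^+$ and $B^+$, and $d(C,Q_i')=q$ for each $i$. Lemma~\ref{lem:bip}, applied to $Q_1',Q_2',Q_3'$ and $A^+,B^+,C$, gives a $q$-fat $K_{3,3}$.
\end{proof}

\begin{proof}[Proof of \ref{O2}]
We use the objects constructed for $Z'$, so that now $y=z+W-1000q$. The vertices $a_i^{(z)}$ are pairwise $8W$-apart. We show that the pairs $\{a_1^{(z)},a_2^{(z)}\}$ and $\{a_3^{(z)},a_4^{(z)}\}$ do not interlace in $\partial Z$. By symmetry, neither do $\{a_2^{(z)},a_3^{(z)}\}$ and $\{a_4^{(z)},a_1^{(z)}\}$, and this gives the result.

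At most one of the four arcs between the $\nu(a_i)$ fails to be a finite path of $J$. So we may assume that the arc from $\nu(a_1)$ to $\nu(a_2)$ is such a path, with trace $Q$. By Lemma~\ref{lem:noclaw} with $S=Q$ and $\rho=500q$, the walk $Q$ is at distance more than $500q$ from $\nu(a_3)$ and $\nu(a_4)$. By \eqref{eq:vert}, it is $100q$-apart from $\gamma_{a_3}$ and $\gamma_{a_4}$.

Let $A$ be the union of $Q$, of the anchors of $a_1,a_2$, and of the parts of $\gamma_{a_1},\gamma_{a_2}$ with heights in $[z,y]$. Let $B$ be the union of $Z'$ and of the parts of $\gamma_{a_3},\gamma_{a_4}$ of height at least $z$. These are connected subsets of $Z$, and they are $100q$-apart. By \ref{O1}, the two pairs do not interlace.
\end{proof}

\section{Construction of the planar graph}\label{sec:planar}

The aim of this section is the following statement.

\begin{proposition}\label{prop:planar}
There is an absolute constant $C$ such that the following holds. If $G$ is triangle-generated and has no $q$-fat $K_{3,3}$ minor, then there is a planar graph $P$ as in Theorem~\ref{thm:main}, with $Cq$ in place of $c(q+\kappa)$.
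\end{proposition}

\subsection{Frames and the inductive statement}

A \emph{frame} is a finite set $F\subset V(G)$ that is closed under taking parents, and such that $F\cap\partial Z$ is connected or empty for every $z\ge1$ and every component $Z$ of $\{h\ge z\}$. Every finite set lies in a frame: going down through the heights, add connecting paths using Lemma~\ref{lem:conn}, and then add parents. Until Section~\ref{sec:conclusion}, we fix a frame $F$ and write $Z$ and $\partial Z$ for their intersections with $F$. These sets are connected. Distances are still measured in $G$.

Set $r=10W$ and $M=100r$. A \emph{labelled graph} is a finite graph $\Pi$ with a map $\lambda:V(\Pi)\to V(G)$. A path of $\Pi$ is \emph{$\rho$-close} to $v\in V(G)$ if all its labels are within distance $\rho$ of $v$.

\begin{proposition}\label{prop:ind}
Let $z$ be a positive multiple of $W$, and let $Z$ be a component of $\{h\ge z\}$. There is a labelled graph $\Pi(Z)$ drawn without crossings in a closed disc, whose vertices on the boundary circle are the points of $\partial Z$, in their cyclic order and labelled by themselves. There is also a map $s:Z\to V(\Pi(Z))$ with the following properties.
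\begin{enumerate}[label=\textup{(P\arabic*)}]
\item\label{P1} If $h(v)\le z+20q$, then $s(v)=v^{(z)}$. If $uv$ is an edge between two such vertices, then $s(u)$ and $s(v)$ are joined by a path that is $2r$-close to $u$.
\item\label{P2} For all $v\in Z$, we have $d(\lambda(s(v)),v)\le20M$. For every edge $uv$ of $Z$, the vertices $s(u)$ and $s(v)$ are joined by a path that is $20M$-close to $u$.
\end{enumerate}
\end{proposition}

We argue by downward induction on $z$, which is possible because $F$ is finite. The new paths built at each step use only \ref{P1} from the previous step, so the constants do not deteriorate. Consecutive steps are glued by the following lemma.

\begin{lemma}\label{lem:braid}
Let $S\subset V(G)$ be finite and connected. Consider two cyclic orders on $S$ that agree, up to reversal, on each set of four points that are pairwise $r$-apart. After possibly reversing one order, place $S$ on the two boundary circles of an annulus according to the two orders. Then one can join the two copies of each $x\in S$ by an arc, with finitely many intersections in all, so that the arcs of $x$ and $x'$ meet only if $d(x,x')\le20r$.
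\end{lemma}

\begin{proof}
Let $S_0\subset S$ be a maximal set of points that are pairwise $2r$-apart. If $|S_0|\le4$, then $S$ has diameter at most $20r$, and any arcs in general position will do. Assume that $|S_0|\ge5$.

A cyclic order is determined up to reversal by which pairs interlace. So the two orders agree up to reversal on any set of points that are pairwise $r$-apart. Reverse one of them if needed so that they agree on $S_0$, and give each point of $S_0$ the same angle on both circles.

For $x\in S$, let $S_x$ be the set of points of $S_0$ at distance at least $r$ from $x$. It omits at most one point of $S_0$. The orders agree on $S_x\cup\{x\}$, so the two angles of $x$ lie in the same interval between consecutive points of $S_x$. Draw the arc of $x$ by letting the angle vary linearly with the radius inside this interval.

Suppose that $d(x,x')\ge r$. Then $S_x\cap S_{x'}$ has at least three points, so the orders agree on $(S_x\cap S_{x'})\cup\{x,x'\}$. Either the two arcs lie in different sectors determined by $S_x\cap S_{x'}$, or they lie in the same sector and start and end in the same order. In both cases they are disjoint.
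\end{proof}

\subsection{Chords and cells}

Fix $z$ and $Z$ as in Proposition~\ref{prop:ind}, and set
\[
z_1=z+W,\qquad z_2=z_1+10q,\qquad z_3=z_1+20q.
\]
Place $\partial Z$ on the unit circle in its cyclic order. The \emph{foot} of $v\in Z$ is $\hat v=v^{(z)}$. The \emph{chord} of an edge $uv$ of $Z\cap\{h\le z_3\}$ is the straight segment $[\hat u,\hat v]$, which may be a point. It is \emph{low} if $h(u),h(v)\le z_2$. Single points of $\partial Z$ also count as low chords.

The two ends of a chord are joined, along $\gamma_u$, the edge $uv$ and $\gamma_v$, by a connected subset of $Z$ of diameter at most $3W$. Applying \ref{O1} to these sets gives
\begin{equation}\label{eq:cross}
\text{if two chords meet, then their ends are pairwise within distance $r$.}
\end{equation}

Let $\AAA$ be the union of the low chords. It is connected, because $\partial Z$ is. Label each $\xi\in\AAA$ by an end $\lambda(\xi)$ of a low chord through $\xi$, with $\lambda(\xi)=\xi$ on $\partial Z$. By \eqref{eq:cross}, all labels on a low chord are within distance $r$ of both its ends. The \emph{width} of a subset of $\AAA$ is the diameter in $G$ of its set of labels.

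If $|\partial Z|\ge2$, a \emph{cell} is a component of the open disc minus $\AAA$; otherwise there are no cells. Each cell $\Phi$ is convex. A \emph{side} of $\Phi$ is a low chord containing a segment of its boundary $\partial\Phi$. A side \emph{hides} the points of the closed half-plane that it bounds and that does not contain $\Phi$. Fix a point of $\Phi$, and let $p=p_\Phi$ be the radial projection from this point onto $\partial\Phi$. It is continuous outside $\Phi$ and preserves the cyclic order of $\partial Z$. We use two facts.
\begin{enumerate}[label=\textup{(F\arabic*)}]
\item\label{F1} For $\xi\in\AAA$, the point $p(\xi)$ lies on a side that hides $\xi$. This also holds if $p(\xi)$ is on the circle, since every point of $\partial Z$ is an end of a non-degenerate low chord.
\item\label{F2} Two sides that hide a common point of the closed disc meet. Indeed, if they are disjoint, then each lies on the same side of the other as $\Phi$, so they cut off disjoint parts of the disc.
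\end{enumerate}

A \emph{lobe} is a component $Y$ of $Z\cap\{h\ge z_2\}$. Let $\widehat Y\subset\AAA$ be the union of the feet of $\partial Y$ and of the chords of the edges of $\partial Y$. It is connected. For a given cell $\Phi$, put $I_Y=p(\widehat Y)$. This is a subset of $\AAA$, and it is either a closed arc of $\partial\Phi$ or all of $\partial\Phi$.

\begin{lemma}\label{lem:overlap}
If $I_Y\cap I_{Y'}$ contains an arc of width more than $M$, then $Y$ and $Y'$ lie in the same component of $\{h\ge z_1\}$.
\end{lemma}

\begin{proof}
If one side hid all of $\widehat Y$, then $I_Y$ would have width at most $6r$, by \ref{F1}, \ref{F2} and \eqref{eq:cross}. So this does not happen. As $\widehat Y$ is connected, every point of $I_Y$ therefore lies on a side that meets $\widehat Y$. The same holds for $Y'$.

Labels vary by at most $2r$ along a chord. Hence the arc contains points $\xi_1,\dots,\xi_4$, in this order, whose labels are pairwise more than $20r$ apart. Choose a side $\chi_i$ through $\xi_i$ and a chord $e_i$ meeting $\chi_i$, with $e_i\subset\widehat Y$ for odd $i$ and $e_i\subset\widehat{Y'}$ for even $i$. Let $x_i$ be an end of $e_i$, so that $d(x_i,\lambda(\xi_i))\le2r$.

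A side hiding a point of $\chi_i\cup e_i$ meets this set, by connectedness and \ref{F2}. So all labels on $p(\chi_i\cup e_i)$ are within distance $4r$ of $\lambda(\xi_i)$. These four connected subsets of $\partial\Phi$ are thus disjoint, and the $i$th contains $\xi_i$ and $p(x_i)$. It follows that $x_1,\dots,x_4$ appear in this cyclic order or its reverse.

Apply \ref{O1} to the set made of $Y$ and vertical paths from $\partial Y$ to $x_1,x_3$, and to the analogous set for $Y'$. These sets are at distance less than $6q$. The four vertical paths are far from each other, so a geodesic between the sets has an end in $Y\cup Y'$. It therefore stays above height $z_1$, and so do the vertical paths above its ends.
\end{proof}

\subsection{The inductive step}

Let $\Pi_0$ be the plane graph with underlying set $\AAA$ and the following vertices: the points of $\partial Z$, the isolated intersection points of a chord with a low chord, and the points $p_\Phi(x)$ for $x\in\partial Z$ and $\Phi$ a cell. We now add graphs inside each cell $\Phi$.

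\paragraph{Runs} If $I_Y$ is a path of $\Pi_0$, its \emph{core} is the possibly empty subpath formed by the vertices that split $I_Y$ into two paths, each of width more than $M$. If $I_Y=\partial\Phi$, its core is $\partial\Phi$ if this has width more than $M$, and is empty otherwise. Then:
\begin{itemize}
\item if the core is empty, $I_Y$ has width at most $3M$;
\item otherwise, each vertex of $I_Y$ is joined to the core by a subpath of $I_Y$ of width at most $2M$;
\item if the cores of $Y$ and $Y'$ meet, then Lemma~\ref{lem:overlap} applies to $Y$ and $Y'$.
\end{itemize}
A \emph{run} is a component of the union of the cores in $\partial\Phi$. By the last point, all lobes contributing to a run $\varrho$ lie in one component $Z_\varrho$ of $\{h\ge z_1\}$.

Let $S_\varrho$ be the set of $x\in\partial Z_\varrho$ such that $p(\hat x)$ is joined to $\varrho$ by a path of $\partial\Phi\cap\AAA$ of width at most $2M$. We choose for each $x\in S_\varrho$ a vertex $\tau(x)$ of $\varrho$, joined to $p(\hat x)$ by a path of width at most $4M$, so that the $\tau(x)$ are weakly in the cyclic order of the feet $\hat x$. To do so, put $\tau(x)=p(\hat x)$ if this point is in $\varrho$. Otherwise, let $\tau(x)$ be an end of $\varrho$ reached by the path defining $S_\varrho$. This respects the order, unless two of these paths, going in opposite directions, cover the arc complementary to $\varrho$. In that case this arc has width at most $4M$, and we send all these $x$ to the same end.

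\paragraph{Inserting the next layer} Runs are disjoint, so we can choose disjoint discs in the closure of $\Phi$, one along each run. Inside the disc of $\varrho$, draw a copy of $\Pi(Z_\varrho)$ surrounded by an annulus.

Order $\partial Z_\varrho$ by the feet of its points, breaking ties arbitrarily. By \ref{O2}, Lemma~\ref{lem:braid} applies to this order and to the cyclic order of $\partial Z_\varrho$. Reflect the copy if needed, and draw the arcs given by the lemma in the annulus. Make their ends and intersections into vertices, each labelled by some $x$ whose arc contains it. Finally, for $x\in S_\varrho$, join the outer end of its arc to $\tau(x)$. This creates no crossing, and it ensures the following.
\begin{equation}\label{eq:attach}
\begin{minipage}{0.86\textwidth}
If $x\in S_\varrho$ and $d(x,\lambda(p(\hat x)))\le10r$, then $p(\hat x)$ is joined to the vertex $x$ of the copy by a path that is $(4M+10r)$-close to $x$.
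\end{minipage}
\end{equation}

\begin{lemma}\label{lem:pass}
Let $uv$ be an edge of $Z\cap\{h\le z_3\}$. Any two vertices of $\Pi_0$ on its chord are joined, in the graph built so far, by a path that is $5M$-close to $u$.
\end{lemma}

\begin{proof}
If the chord is contained in $\AAA$, we follow it. Otherwise $uv$ lies in a lobe $Y$, and it suffices to join two consecutive points $\xi,\xi'$ of $\AAA$ on the chord. Name them so that $\xi$ is the one nearer to $\hat u$. The open segment between them lies in a cell $\Phi$.

A side through $\xi$ hides $\hat u$. By \ref{F1} and \ref{F2}, it meets a side through $p(\hat u)$. By \eqref{eq:cross}, following these two sides joins $\xi$ to $p(\hat u)$ by a path that is $5r$-close to $u$. Likewise, we join $\xi'$ to $p(\hat v)$ by a path that is $5r$-close to $v$.

Both $p(\hat u)$ and $p(\hat v)$ lie in $I_Y$. If the core of $I_Y$ is empty, we join them along $I_Y$. Otherwise the core lies in a run $\varrho$, and $u^{(z_1)},v^{(z_1)}\in S_\varrho$. We enter the copy of $\Pi(Z_\varrho)$ by \eqref{eq:attach}, go from $u^{(z_1)}$ to $v^{(z_1)}$ by \ref{P1}, and leave by \eqref{eq:attach}.
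\end{proof}

It remains to decide which copy represents the vertices of large height.

\begin{lemma}\label{lem:top}
Let $U$ be a component of $Z\cap\{h\ge z_3\}$, and let $Z'$ be the component of $\{h\ge z_1\}$ containing it. After possibly adding one more copy of $\Pi(Z')$ without creating crossings, there is a copy of $\Pi(Z')$ with the following property. For every $v\in\partial U$, the foot $\hat v$ is joined to the vertex $v^{(z_1)}$ of this copy by a path that is $16M$-close to $v$.
\end{lemma}

\begin{proof}
Suppose first that $\partial U$ has diameter at most $10M$. Pick $w\in\partial U$. Draw a new copy of $\Pi(Z')$ in a face next to $\hat w$, and join its vertex $w^{(z_1)}$ to $\hat w$. For $v\in\partial U$, take a path from $v$ to $w$ in $\partial U$. Follow it from $\hat v$ to $\hat w$ by Lemma~\ref{lem:pass}, and follow it back inside the copy by \ref{P1}.

Suppose now that $\partial U$ has diameter more than $10M$. Let $\chi$ be a non-degenerate low chord. Call a foot of $\partial U$ \emph{far from $\chi$} if it is at distance more than $r$ from both ends of $\chi$. Two such feet cannot lie on opposite sides of $\chi$. Indeed, $U$ together with vertical paths to these feet would be $10q$-apart from the connected set defining $\chi$, which has height at most $z_2$. This would contradict \ref{O1}.

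As $\partial U$ is connected, it has four feet that are pairwise more than $3r$ apart, and at most one of them fails to be far from $\chi$. Let $\mathcal H_\chi$ be the open half-plane bounded by $\chi$ that contains the feet far from $\chi$. Any three of these half-planes share a foot, hence share a point of the open disc. By Helly's theorem, they all contain a common cell $\Phi$.

Let $v\in\partial U$, and let $\chi$ be a side of $\Phi$ through $p(\hat v)$ that hides $\hat v$. Then $\hat v\notin\mathcal H_\chi$, so $\hat v$ is not far from $\chi$, and $d(\hat v,\lambda(p(\hat v)))\le2r$. Let $Y$ be the lobe containing $U$. Since the last bound holds for all $v\in\partial U$, the set $I_Y$ has width more than $3M$. Its core is therefore non-empty and lies in a run $\varrho$, and $v^{(z_1)}\in S_\varrho$ for all $v\in\partial U$. We use the copy attached to $\varrho$.

By \eqref{eq:attach}, it remains to join $\hat v$ to $p(\hat v)$. If $\hat v\in\chi$, we follow $\chi$. Otherwise, take a path in $\partial U$ from $v$ to a vertex whose foot is in $\mathcal H_\chi$, and stop at the first edge whose chord meets $\chi$. The earlier feet are hidden by $\chi$, so they are not far from $\chi$, and the vertices visited are within distance $4r$ of $v$. Lemma~\ref{lem:pass} leads from $\hat v$ to a point of $\chi$, and we continue along $\chi$ to $p(\hat v)$.
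\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:ind}]
Let $\Pi(Z)$ be the graph obtained after applying Lemma~\ref{lem:top} to every $U$. If $h(v)<z_3$, set $s(v)=\hat v$. If $v\in U$, let $s(v)$ be the image of $v$ in the copy chosen for $U$. For $v\in\partial U$, this image is $v^{(z_1)}$, by \ref{P1} for that copy.

Property \ref{P1} holds because the edges concerned have low chords. In \ref{P2}, the bound on labels is clear. Edges inside some $U$ are handled by the induction hypothesis, and edges below height $z_3$ by Lemma~\ref{lem:pass}. An edge between heights $z_3-1$ and $z_3$ is handled by Lemma~\ref{lem:pass} followed by Lemma~\ref{lem:top}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:planar}}\label{sec:conclusion}

Take the graphs $\Pi(Z)$ for all components $Z$ of $\{h\ge W\}$ meeting $F$. Join all their boundary vertices to one new vertex labelled $o$, and let $s$ send every vertex of height less than $W$ to this new vertex. We obtain a planar labelled graph $\Pi$ in which \ref{P2} holds for all vertices and edges of $G[F]$.

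For $v\in F$, consider the subgraph of $\Pi$ induced by the vertices whose label is within distance $20M$ of $v$, and let $R_v$ be the component of $s(v)$ in it. The intersection graph $S$ of the sets $R_v$ is a string graph. By \ref{P2}, it contains $G[F]$. Moreover, vertices adjacent in $S$ are within distance $40M$ in $G$. Theorem~\ref{thm:davies} gives a planar graph $P_F$ on $F$ and an absolute constant $C$ such that $d_G\le Cq\,d_{P_F}$ on $F$, and $d_{P_F}(u,v)\le162$ for every edge $uv$ of $G[F]$.

If $G$ is finite, take $F=V(G)$ and $P=P_F$. Otherwise, choose an ultrafilter on the set of frames that contains $\{F:v\in F\}$ for every vertex $v$. Let $P^*$ be the ultraproduct of the graphs $P_F$. Every finite subgraph of $P^*$ embeds in some $P_F$, so $P^*$ is planar. It contains $V(G)$ diagonally, and the two bounds above pass to it. For each edge of $G$, choose a path of length at most $162$ in $P^*$ between its ends. The union $P$ of these paths is as required.\qed

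\section{Proofs of Theorem~\ref{thm:main} and its corollaries}\label{sec:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $q'=\lceil q/\kappa\rceil+2$. By Lemma~\ref{lem:power}, $G^\kappa$ is triangle-generated and has no $q'$-fat $K_t$ minor. By Propositions~\ref{prop:k3m} and~\ref{prop:amp}, it has no $c'q'$-fat $K_{3,3}$ minor, where $c'$ depends only on $t$. Apply Proposition~\ref{prop:planar} to $G^\kappa$. We conclude using $d_{G^\kappa}\le d_G\le\kappa\,d_{G^\kappa}$ and $\kappa q'\le q+3\kappa$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:conj}]
Let $G$ be $\kappa$-generated with no $q$-fat $X$ minor. Then $G$ has no $q$-fat $K_t$ minor, where $t=|V(X)|$. If $X$ is not planar, the graph given by Theorem~\ref{thm:main} has no $X$ minor.

If $X$ is planar, Lemma~\ref{lem:power} and Corollary~\ref{cor:grid} show that $G$ has no $L$-fat $K_3$ minor, for some $L=L(X,q,\kappa)$. A graph with no $L$-fat $K_3$ minor is quasi-isometric to a tree, with constants depending only on $L$ \cite{Man,GP}. A tree has no $X$ minor, since $X$ contains a cycle.
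\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tri}]
Asymptotic minors are invariant under quasi-isometries of length spaces \cite[Observation~2.4]{GP}. A simply connected length space is quasi-isometric to the graph joining its points at distance less than $1$. This graph is triangle-generated, as one sees by finely triangulating null-homotopies. So we may assume that $G$ is a $\kappa$-generated graph.

If $K_3$ is not an asymptotic minor, we are in the first case \cite{Man,GP}. Otherwise, Lemma~\ref{lem:power} and Corollary~\ref{cor:grid} show that all finite planar graphs are asymptotic minors. If in addition some finite graph is not an asymptotic minor, then Theorem~\ref{thm:main} puts us in the second case. The three cases are clearly exclusive.
\end{proof}

\section{Weakening the hypothesis on cycles}\label{sec:question}

The coarse Menger theorem of \cite{Alb} uses short generating cycles only through the connectivity of cutsets. The same is true of our Sections~\ref{sec:orders} and~\ref{sec:planar}, which use them only through Lemma~\ref{lem:conn}. In contrast, Claim~\ref{cl:full} needs the cycle space itself.

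This cannot be avoided. Fine regular triangulations of the projective plane satisfy the conclusion of Lemma~\ref{lem:conn}, because the projective plane is unicoherent. They contain arbitrarily fat $K_{3,3}$ minors, but no $K_7$ minor. It is natural to ask whether this is the only obstruction.

\begin{question}
Let $G$ be a graph whose minimal cutsets are uniformly coarsely connected, and suppose that some finite graph is not an asymptotic minor of $G$. Is $G$ quasi-isometric, with constants depending only on these data, to a graph whose blocks are planar or projective-planar?
\end{question}

\end{document}
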